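# Interval Editing is fixed-parameter tractable, and Interval Edge Deletion has a polynomial kernel

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that one can decide in time $2^{k^{O(1)}}n+n^{O(1)}$ whether an $n$-vertex graph can be made an interval graph by at most $k$ edge insertions and deletions. We also give a deterministic polynomial kernel for the variant that allows only deletions. Both questions are listed as open in the survey of Crespelle, Drange, Fomin and Golovach. The proofs extend the branch reductions that Bessy, Paul and Perez introduced for 3-leaf powers.

## 1. Introduction

Given a graph $G$ and an integer $k$, **Interval Editing** asks for a set $F$ of at most $k$ vertex pairs such that $G\triangle F$ is an interval graph. **Interval Edge Deletion** also requires $F\subseteq E(G)$. Both problems are NP-complete [8, 14]. The parameter is $k$.

**Previous results.** The best known classification of modification to interval graphs is as follows.

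| Operation | Fixed-parameter tractable | Polynomial kernel |
|---|---|---|
| vertex deletion | Cao and Marx [11] | Agrawal et al. [1] |
| edge insertion | Villanger et al. [19] | Sheng, Bai and Xiao [18] (2026) |
| edge deletion | Cao [9] | open; **Theorem 2** |
| edge insertion and deletion | open; **Theorem 1** | open |

The two questions that we answer are posed explicitly in [13]. Editing was known to be fixed-parameter tractable for chordal graphs [12] and for unit interval graphs [10]. For interval graphs we know of no earlier bound better than the trivial $n^{O(k)}$. Cao's deletion algorithm takes $k^{O(k)}$ times linear time, which gives only an exponential kernel. The kernels in [3, 18] for proper interval and interval graphs concern insertions only.

**New results.**

**Theorem 1.** Interval Editing can be solved in time $2^{k^{O(1)}}n+n^{O(1)}$.

**Theorem 2.** Interval Edge Deletion has a deterministic polynomial kernel. Moreover, every instance can be reduced in polynomial time to an equivalent edge-weighted instance with $O(k^{30})$ vertices, budget $k$, and weights in $\{1,\dots,k+1\}$.

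Both rest on the following reduction.

**Theorem 3.** There is a bound $\omega=O(k^9)$ with the following property. For either problem, a polynomial-time algorithm correctly rejects $(G,k)$ or returns an equivalent instance $(G^*,k)$, where $G^*$ is a subgraph of $G$. If it is a yes-instance, then $G^*$ has pathwidth less than $\omega$.

**Ideas and credit.** Bessy, Paul and Perez [2] shrink classes of true twins and then shrink *branches*, which are parts of the input that already have the target structure. A gluing theorem shows that edits deep inside a branch can be undone, except for a minimum cut. A hypothetical solution then shows that a large yes-instance contains a large branch.

We follow this plan twice. In interval graphs, a branch need not be attached by a join, and a large clique need not contain twins. Section 3 therefore introduces a new kind of branch, a *ladder*, which lives in a large clique. Section 5 proves a minimum-cut rule for branches with arbitrary clique boundaries.

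Reducing cliques and then using bounded width follows Marx [15]. The dynamic program in Section 4 is in the spirit of [17]. Ordering intervals by right endpoints is classical; see [16].

## 2. Preliminaries

We assume $1\le k\le n^2$. Neighbourhoods without a subscript are taken in $G$. For a set $X$, $N(X)$ is its set of neighbours outside $X$, and $N[X]=X\cup N(X)$.

A *solution* is an interval graph $H=G\triangle F$ for an allowed set $F$. A vertex is *dirty* if it belongs to a pair of $F$, and *clean* otherwise. At most $2k$ vertices are dirty.

A *model* $J$ assigns closed intervals $J(v)=[\ell(v),r(v)]$ to the vertices. Whenever we choose a model of an interval graph, we take its endpoints to be distinct. We say that $u$ is *left of* $v$ if $r(u)<\ell(v)$. Interval graphs can be recognized, and models found, in polynomial time [7].

To *restrict* a model to a segment, intersect all intervals with it. By the Helly property, this gives a model of the subgraph induced by the vertices that meet the segment.

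A graph $M$ **accepts** a pair $(P,Q)$ of vertex sets if it has a model inside $[0,1]$ in which all intervals of $P$ contain $0$ and all intervals of $Q$ contain $1$. Endpoints may coincide here. Acceptance is preserved by swapping $P$ and $Q$, by taking subsets, and by adding universal vertices of $M$ to either set.

**Lemma 4.** Acceptance can be tested, and a witnessing model found, in polynomial time.

*Proof.* The sets $P$ and $Q$ must be cliques. Add a new induced path $p'pzqq'$, and join $z$ to $V(M)$, $p$ to $P$, and $q$ to $Q$. If $M$ accepts $(P,Q)$, the result is an interval graph. Conversely, in any model $J$ of the result, $p$ and $q$ contain opposite ends of $J(z)$. Restrict to $J(z)$, and collapse each of $J(z)\cap J(p)$ and $J(z)\cap J(q)$ to a point. Since $P$ and $Q$ are cliques, this adds no edge to $M$. ∎

Let $J$ be a model of $H$. Its **demand** at a vertex $y$ is the pair $(P,Q)$, where $P$ consists of the vertices of $N_H[y]$ that have an $H$-neighbour left of $y$, and $Q$ is defined likewise on the right.

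**Lemma 5 (gluing).** Let $(P,Q)$ be this demand, and let $Q^*\subseteq Q$. Let $M$ be a graph on $N_H[y]$ that accepts $(P,Q^*)$. Replace $H[N_H[y]]$ by $M$, and delete all edges between $Q\setminus Q^*$ and the vertices right of $y$. The result is an interval graph.

*Proof.* Place the accepting model of $M$ in $J(y)$. Vertices of $P$ keep the parts of their old intervals left of $J(y)$, and vertices of $Q^*$ keep the parts right of it. Discard all other parts of the old intervals of $N_H[y]$. ∎

Our first rule is a form of the critical clique rule of [2].

**Rule 1.** If $2k+2$ vertices have the same closed neighbourhood, delete one of them.

This rule is *safe*, meaning that it preserves the answer. Interval graphs are closed under vertex deletion. Conversely, in a solution for the smaller graph one of the remaining twins is clean, and the deleted vertex can copy its interval.

## 3. Ladders

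### 3.1 Basic properties

A **ladder** of length $s\ge1$ is a sequence $y_0,\dots,y_s$ of pairwise adjacent vertices such that:

- for each vertex $v$, the truth value of "$v\in N[y_i]$" changes at most once as $i$ increases;
- each **layer** $U_i=N[y_{i-1}]\setminus N[y_i]$, for $1\le i\le s$, is nonempty.

Thus a vertex of $U_i$ is adjacent to $y_j$ exactly when $j<i$. The layers are disjoint and contain no $y_j$, and
$$N[y_i]\setminus N[y_j]=U_{i+1}\cup\dots\cup U_j\qquad(i<j).\tag{1}$$
Every subsequence with at least two terms is again a ladder.

Let $L$ be the union of the layers. Let $\Gamma$ be obtained from $G[L\cup N[y_s]]$ by making $N[y_s]$ a clique. The ladder is **flat** if $\Gamma$ accepts $(\emptyset,N[y_s])$. A layer $U_i$ is flat if the ladder $y_{i-1},y_i$ is flat.

**Lemma 6.**

(a) Suppose that a model contains the vertices $L\cup N[y_s]$ and agrees with $G$ on every pair of them that meets $L\cup\{y_s\}$. If all of $L$ lies on one side of $y_s$, then the ladder is flat.

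(b) If a ladder is flat, so is every consecutive subladder. Moreover, $L$ has a linear order $\prec$ that lists $U_1,\dots,U_s$ in turn and has the following *suffix property*. If $u\prec u'$, and $w$ is a neighbour of $u$ with $u'\prec w$ or $w\in N[y_s]$, then $w$ is adjacent to $u'$.

*Proof.* (a) Say $L$ is on the left. Extend all intervals of $N[y_s]$ to the far right. They already meet $y_s$, so they gain no neighbour in $L$.

(b) In an accepting model of $\Gamma$, every $y_j$ contains the point $1$. Hence $U_1,\dots,U_j$ lie left of $y_j$, and (a) applies to every consecutive subladder. Order $L$ by right endpoints, breaking ties arbitrarily. Then $U_1,\dots,U_j$ precede the later layers, since those meet $y_j$. In the suffix property, the interval of $w$ contains $r(u')$. ∎

In a flat ladder, fix this order and let $a_i$ be the last vertex of $U_i$. A vertex of $N[y_i]$ lies in $N[y_s]$ or in a layer after $U_i$. Therefore
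$$\text{if } w\in N[y_i]\text{ has a neighbour in }U_1\cup\dots\cup U_i,\text{ then }w\in N(a_i).\tag{2}$$

**Lemma 7.** Let $H$ be an interval graph in which $y_{i-1}$ and $y_i$ have the same neighbourhoods as in $G$. Let $(P,Q)$ be the demand at $y_i$ of a model of $H$.

(a) If some vertex of $U_i$ is left of $y_i$, then $P=N_H(a)\cap N[y_i]$ for some $a\in U_i$. The same holds for $Q$ on the right.

(b) Suppose that the ladder is flat, the vertices of $U_i$ have the same neighbourhoods in $H$ as in $G$, and $a_i$ is left of $y_i$. Then $P=N(a_i)\cap N[y_i]=N(U_i)\cap N[y_i]$.

*Proof.* Among the vertices left of $y_i$, let $a$ have the largest right endpoint. Then $P=N_H(a)\cap N[y_i]$. The interval of $y_{i-1}$ meets both $y_i$ and a vertex left of $y_i$, so it contains $r(a)$. Hence $a\in U_i$. Part (b) follows from (a) and (2). ∎

### 3.2 The ladder rule

For $1\le i\le s$, define
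$$E_i=\{w\in N[y_i] : w\text{ has a neighbour outside }N[y_i]\text{ but none in }U_i\}.$$
Put $c=6k+3$ and $m=2c$. A ladder of length $m$ is **reducible** if it has one of the following types.

- **Type I.** The ladder is flat. For every $i$, we have $E_i\cap L=\emptyset$, and either $E_i\cap N[L]=\emptyset$ or $|E_i\setminus N[L]|\ge 2k+1$.
- **Type II.** We have $N[y_0]\supseteq\dots\supseteq N[y_m]$, the graph $\Gamma$ is an interval graph, and no layer is flat.

Both types can be tested in polynomial time by Lemma 4.

**Rule 2.** Given a reducible ladder, delete the set $\Phi$ of all edges between $y_c$ and $U_{c+1}$.

**Lemma 8.** Rule 2 is safe for both problems.

*Proof.* Let $\{G_1,G_2\}=\{G,G-\Phi\}$, in either order. Suppose that $H=G_1\triangle F$ is an interval graph and $|F|\le k$. We find $F'\subseteq F\setminus\Phi$ such that $G_2\triangle F'$ is an interval graph. This proves both directions for both problems. All ladder notation refers to $G$.

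Call $\{y_{h-1},y_h,y_{h+1}\}\cup U_h\cup U_{h+1}$ the *margin* at $h$. There are $2k+1$ disjoint margins with $1\le h\le c-2$, and as many with $c+2\le h\le m-1$. Choose $i$ in the first range and $j$ in the second so that both margins are clean. They contain no end of an edge of $\Phi$. So their vertices have the same neighbourhoods in $G$, $G-\Phi$ and $H$.

Put
$$Z=N[y_i],\qquad U=U_{i+1}\cup\dots\cup U_j,\qquad Z'=Z\setminus U=N[y_i]\cap N[y_j].$$
Let $M$ be the graph on $Z$ that agrees with $G_2$ on pairs meeting $U$, and with $H$ on pairs inside $Z'$. Every pair of $\Phi$ lies inside $Z$ and meets $U$.

Let $J$ be a model of $H$, with demand $(P,Q)$ at $y_i$. Let $Q^*$ consist of the vertices of $Q$ that have a $G$-neighbour outside $Z$. **It suffices to prove that $M$ accepts $(P,Q^*)$.** Indeed, Lemma 5 then gives an interval graph that agrees with $G_2$ on $\Phi$, and with $G_2$ or $H$ on every other pair.

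**Type I.** Choose the orientation of $J$ so that $a_i$ is left of $y_i$. By Lemma 7(b), $P=N(a_i)\cap Z=N(U_i)\cap Z$. Hence $Q^*\setminus P\subseteq E_i$. Also $E_i\subseteq Z'$, because $E_i\cap L=\emptyset$. The vertices of $P\cap Q$ cover $J(y_i)$, so they too lie in $Z'$. Thus $Q^*\subseteq Z'$.

Let $P'=N(a_j)\cap Z'$. We first show that $H[Z']$ accepts $(P',Q^*)$. Restrict $J$ to $Y=J(y_i)\cap J(y_j)$, which gives a model of $H[Z']$.

- Suppose that $a_j$ is left of $y_j$. Then the intervals of $P'$ contain the left end of $Y$, and those of $Q^*$ contain its right end.
- Suppose that $a_j$ is right of $y_j$. Since $a_j$ meets $y_i$, every interval of $Q\cap Z'$ contains $\ell(a_j)$. So $Q\cap Z'\subseteq N[L]$. A clean vertex of $E_i$ has an $H$-neighbour outside $Z$ and is not in $P$, so it lies in $Q\cap Z'$. Consequently $|E_i\setminus N[L]|\le2k$, and the definition of Type I gives $E_i\cap N[L]=\emptyset$. As $Q^*\setminus P\subseteq E_i\cap N[L]$, we get $Q^*\subseteq P\cap Q$. Thus the intervals of $Q^*$ cover $Y$, while those of $P'$ contain its right end. Reflect the restricted model.

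Now take a model of $H[Z']$ in $[0,1]$ that witnesses acceptance of $(P',Q^*)$. Write $U$ as $u_1\prec\dots\prec u_q=a_j$, and choose points $x_1<\dots<x_q<0$.

The $G_2$-neighbours in $U$ of any $w\in Z'$ form a suffix of this order. For $G$ this is Lemma 6(b), and deleting $\Phi$ only shortens the suffix of $y_c$. If the suffix is nonempty and starts at $u_t$, then $w\in P'$, and we extend its interval from $0$ to $x_t$. Give $u_h$ the interval $[x_t,x_h]$, where $t$ is least with $u_t\in N[u_h]$. By the suffix property, this is a model of $M$.

Every vertex of $P$ is adjacent to $a_i\prec u_1$. By the suffix property it is equal or adjacent to $u_1$, which is not incident with $\Phi$. So its interval contains $x_1$, and $M$ accepts $(P,Q^*)$.

**Type II.** We use the following claim twice.

*Claim.* Let $h\in\{i,j\}$, and let $H_1,H_2$ be interval graphs whose vertex sets contain $N[y_0]$. Suppose that in both graphs $y_{h-1},y_h,y_{h+1}$ have the same neighbourhoods as in $G$, and the vertices of $U_h\cup U_{h+1}$ have the same neighbours within $N[y_0]$ as in $G$. Then $H_2[N[y_h]]$ accepts the demand $(P_1,Q_1)$ at $y_h$ of any model $J_1$ of $H_1$.

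*Proof of the claim.* Let $J_2$ be a model of $H_2$. No layer is flat. So by Lemma 6(a), in both models $U_h$ has vertices on both sides of $y_h$, and $U_{h+1}$ has vertices on both sides of $y_{h+1}$. By Lemma 7(a), there are $a,b\in U_h$ with $P_1=N(a)\cap N[y_h]$ and $Q_1=N(b)\cap N[y_h]$.

If $a$ and $b$ are on opposite sides of $y_h$ in $J_2$, restrict $J_2$ to $J_2(y_h)$. Otherwise one of $P_1,Q_1$ contains the other, say $P_1\subseteq Q_1$, and this restriction shows that $H_2[N[y_h]]$ accepts $(\emptyset,Q_1)$.

Let $w\in P_1$. It covers $J_1(y_h)$, so $w\in N[y_{h+1}]$ and $w$ is adjacent to all of $U_{h+1}$. This also holds in $H_2$, so $w$ covers $J_2(y_{h+1})$. Since $N[y_h]=U_{h+1}\cup N[y_{h+1}]$, the vertex $w$ is universal in $H_2[N[y_h]]$. The claim follows.

Let $\Gamma_2=\Gamma$ if $G_2=G$, and $\Gamma_2=\Gamma-\Phi$ otherwise. In the second case $y_c$ has become a true twin of $y_{c+1}$. So in both cases $\Gamma_2$ is an interval graph on $N[y_0]$.

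Apply the claim with $h=j$ and $(H_1,H_2)=(\Gamma_2,H)$. By Lemma 5, replacing $\Gamma_2[N[y_j]]$ by $H[N[y_j]]$ gives an interval graph $\Gamma^*$, and $\Gamma^*[Z]=M$. Now apply the claim with $h=i$ and $(H_1,H_2)=(H,\Gamma^*)$. It shows that $M$ accepts $(P,Q)$, and hence $(P,Q^*)$. ∎

### 3.3 Finding reducible ladders

**Lemma 9.** A longest ladder can be found in polynomial time.

*Proof.* Try all adjacent pairs $x,z$ as first and last vertices. Put $\Delta(y)=N[y]\triangle N[x]$. Draw an arc $y\to y'$ when $\Delta(y)\subseteq\Delta(y')$ and $N[y]\not\subseteq N[y']$. This digraph is acyclic, and every ladder from $x$ to $z$ is a directed path in it.

Conversely, along a directed path $x=y_0,\dots,y_s=z$, membership in $N[y_i]$ changes at most once and all layers are nonempty. In particular, every $N[y_i]$ contains $N[x]\cap N[z]$, and so contains $x$ and $z$. Hence all $y_j$ lie in $N[x]\cap N[z]$ and are pairwise adjacent. The path is therefore a ladder, and it remains to compute a longest path in an acyclic digraph. ∎

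Put $\lambda=(2k+1)\big((2k+2)m^2+1\big)=O(k^4)$.

**Lemma 10.** In a yes-instance, every ladder of length at least $\lambda$ has a reducible subladder whose indices form an arithmetic progression.

*Proof.* Fix a solution $H$ with model $J$. The ladder has $2k+1$ disjoint consecutive subladders of length $(2k+2)m^2$. In one of them, all ladder vertices and layers are clean. Split it into $m$ consecutive *sections* of length $(2k+2)m$.

Suppose that no section is flat. Consider the ladder formed by the $m+1$ ends of the sections, and renumber it $y_0,\dots,y_m$. None of its layers is flat. By Lemma 6(a), $U_i$ has vertices on both sides of $y_i$ in $J$. Hence $J(y_{i-1})\supseteq J(y_i)$, and the neighbourhoods are nested. Keeping the vertices of $N[y_0]$ and collapsing $J(y_m)$ to a point gives a model of $\Gamma$. This ladder has Type II.

Otherwise, renumber a flat section $y_0,\dots,y_s$. Split it into consecutive *blocks* $0,\dots,2k+1$ of length $m$, and let $L_b$ be the union of the layers of block $b$. Every block is flat, and each $E_i$ is the same in its block as in the section. If some block $b$ has $E_i\cap N[L_b]=\emptyset$ for all its layers $U_i$, it has Type I.

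In the remaining case, choose for each $b=1,\dots,2k+1$ a layer $U_{i_b}$ of block $b$ and a vertex $w_b\in E_{i_b}\cap N[L_b]$. By (2),
$$w_b\notin N[U_1\cup\dots\cup U_{i_b}].\tag{3}$$
So the $w_b$ are distinct and lie outside $N[L_0]$. We show that block $0$ has Type I. Fix $1\le i\le m$.

First, $w_b\in N[y_i]$. This is clear if $w_b$ lies in a layer, since that layer comes after $U_{i_b}$. Otherwise $w_b\in N[y_s]$, and $w_b$ has a neighbour $u\in L_b$. If $w_b\notin N[y_i]$, then $y_i,u,w_b,y_s$ induce a 4-cycle with three clean vertices. This cycle is also induced in $H$, which is impossible.

Next, $w_b$ has a neighbour outside $N[y_{i_b}]$. By (1) and (3), that neighbour is outside $N[y_i]$. Thus $w_b\in E_i$ for every $b$, and $|E_i\setminus N[L_0]|\ge2k+1$.

Finally, suppose that $u\in E_i\cap L_0$. Choose a clean $w_b$, and orient $J$ so that $a_i$ is left of $y_i$. By Lemma 7(b), neither $u$ nor $w_b$ has a neighbour left of $y_i$. Both are clean and have neighbours outside $N[y_i]$, so both contain $r(y_i)$. This contradicts $w_b\notin N[L_0]$. ∎

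**Proof of Theorem 3.** Apply Rule 1 whenever possible, and compute a longest ladder. If its length is at least $\lambda$, test all its subladders of length $m$ with indices in arithmetic progression. Apply Rule 2 to a reducible one, or reject if there is none. Repeat until Rule 1 does not apply and all ladders have length less than $\lambda$. Each step removes a vertex or an edge, so the running time is polynomial.

Let $H$ be a solution for the final graph $G^*$, and let $K$ be a clique of $H$. From the clean vertices of $K$, choose one representative for each closed neighbourhood. Order the representatives by inclusion of closed neighbourhoods.

A chain, listed in decreasing order, is a ladder. In an antichain, no interval contains another in a model of $H$, so the left and right endpoints have the same order. These intervals share a point, so every interval of the model meets a prefix or a suffix of them. Incomparability makes the layers nonempty. Hence an antichain is also a ladder.

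Chains and antichains thus have at most $\lambda$ elements. By Dilworth's theorem there are at most $\lambda^2$ representatives, and so $|K|\le(2k+1)\lambda^2+2k$.

The maximal cliques of $H$, in model order, form a path decomposition of $H$. Add one end of each deleted edge to every bag. This gives a path decomposition of $G^*$ with bags of size at most
$$\omega:=(2k+1)\lambda^2+3k=O(k^9).\qquad∎$$

## 4. Proof of Theorem 1

Apply Theorem 3 and call the result $G$. By [4, 5], in time $2^{\omega^{O(1)}}n$ we can find a path decomposition with bags of size at most $\omega$, or conclude that none exists and reject. View the decomposition as a sequence of $2n$ steps, each introducing or forgetting one vertex.

Consider the following nondeterministic procedure. It may *flag* at most $2k$ vertices, each at the moment it is introduced. A vertex is *active* if it is flagged or belongs to the current bag. The procedure maintains a closed *blocked set* $B\subseteq\mathbb R$, initially empty.

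- When $v$ is introduced, choose for it an interval with new endpoints, disjoint from $B$. Pay one for each other active vertex $u$ such that the intersection of the two intervals disagrees with the adjacency of $u,v$ in $G$.
- When an unflagged vertex is forgotten, add its interval to $B$.

A run succeeds if it pays at most $k$. A forgotten vertex has no $G$-neighbour introduced later. So the final model of a run differs from $G$ exactly on the pairs paid for. Conversely, any solution gives a successful run: follow its model and flag its dirty vertices.

It remains to bound the information that a run needs. A *hole* is a bounded component of $\mathbb R\setminus B$ containing no endpoint of an active interval. Suppose that no active endpoint separates two holes. Then they lie in the same active intervals. All intervals that a run later places in the first hole can be scaled down together and placed in an unused part of the second. This changes no intersection. We may therefore add the first hole to $B$.

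After doing this exhaustively at each step, $B$ has $O(\omega)$ components. The possible continuations depend only on the amount paid and on the order of the endpoints of the active intervals and of the components of $B$. Bag vertices are recorded with their names and flags. Forgotten flagged vertices need only labels from $\{1,\dots,2k\}$, since they are nonadjacent to all later vertices.

There are thus $2^{O(\omega\log\omega)}$ states per step, and their transitions can be enumerated within the same bound. Dynamic programming decides whether a successful run exists in time $2^{O(\omega\log\omega)}n$. ∎

## 5. Proof of Theorem 2

Apply Theorem 3 and give every edge weight $1$. From now on, weights lie in $\{1,\dots,k+1\}$. A solution is a spanning interval subgraph whose deleted edges have total weight at most $k$. It still has at most $2k$ dirty vertices.

We use only the two rules below. They preserve the answer and take minors, which cannot increase pathwidth. So in a yes-instance all cliques have at most $\omega$ vertices. We reject if a model that we compute shows a larger clique.

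**Rule 3.** Suppose that $G-S$ has $2k+3$ components, each inducing an interval graph and complete to $S$. Delete one of these components.

The set $S$ is the common neighbourhood of two vertices, so the rule can be applied in polynomial time. For safety, take a solution for the smaller graph. Two of the remaining components are entirely clean, and their intervals form two disjoint segments. Immediately after the left segment there is a short segment covered by exactly the intervals of $S$. Insert a model of the deleted component there. The other direction follows by deleting vertices.

We will repeatedly use the following notion. In a model with cliques of size at most $\omega$, consider an open segment $(\alpha,\beta)$. Its *boundary intervals* are those containing $\alpha$ or $\beta$. They have at most $2\omega$ endpoints in the segment. These *cut points* divide it into at most $2\omega+1$ open **cells**. Each boundary interval covers or misses each cell.

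### 5.1 Branches

A **branch** is a component $W$ of $G-(N[x]\cup N[z])$, for some vertices $x,z$, such that $G[N[W]]$ accepts
$$\big(N(W)\cap N(x),\;N(W)\cap N(z)\big).$$
All branches can be listed in polynomial time.

Fix a branch $W$. In an accepting model, extend the intervals of $N(W)$ outward and perturb the endpoints. This gives a model $I$ of $G[N[W]]$ with distinct endpoints, in which each vertex of $N(W)$ extends beyond all of $W$ on some side. In Sections 5.1 and 5.2, $\ell$ and $r$ refer to $I$.

For $a,b\in W$, let $X(a,b)$ be the set of vertices whose intervals lie in $(r(a),\ell(b))$. This is a subset of $W$ with no edge to $a$ or $b$. Every vertex of $N(X(a,b))$ contains $r(a)$ or $\ell(b)$.

The next lemma lets us rebuild the components that a solution forms between two clean vertices. We state it generally enough to cover the undoing of a contraction.

**Lemma 11 (refilling).** Let $X=X(a,b)$ be nonempty. Let $H$ be an interval graph on the disjoint union of $V(G)\setminus X$ and a set $X^\circ$. Assume that:

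- $H-X^\circ$ is a subgraph of $G-X$;
- $N_H(X^\circ)\subseteq N(X)$;
- $a$ and $b$ have the same neighbourhoods in $H$ as in $G$.

Let $D_1,\dots,D_s$ be the components of $H[X^\circ]$, and put $R_t=N_H(D_t)$. Partition $X$ into possibly empty sets $X_1,\dots,X_s$. Assume that every vertex of $R_t$ complete to $D_t$ in $H$ is complete to $X_t$ in $G$. Then
$$H'=(H-X^\circ)\cup\bigcup_t G[X_t\cup R_t]$$
is a spanning interval subgraph of $G$.

*Proof.* In a model $J$ of $H$, the intervals of $D_t$ form a segment $Y_t$. These segments are disjoint. Exactly the vertices of $D_t\cup R_t$ meet $Y_t$; in particular, $a$ and $b$ do not.

Fix $t$, and put $M_t=G[X_t\cup R_t]$. Let $P$ and $Q$ consist of the vertices of $R_t$ that contain the left and right end of $Y_t$, respectively. We show that $M_t$ accepts $(P,Q)$.

Put $R^a=R_t\cap N(a)$ and $R^b=R_t\cap N(b)$, so that $R_t=R^a\cup R^b$. Restricting $I$ to $[r(a),\ell(b)]$ shows that $M_t$ accepts $(R^a,R^b)$. A vertex of $P\cap Q$ covers $Y_t$, so by the assumptions it is universal in $M_t$. Up to symmetry there are two cases.

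- In $J$, $a$ is left of $Y_t$ and $b$ is right of it. Then $R^a\subseteq P$ and $R^b\subseteq Q$. Hence $P\subseteq R^a\cup(P\cap Q)$ and $Q\subseteq R^b\cup(P\cap Q)$.
- Both are left of $Y_t$. The one that ends later in $J$ is adjacent to all of $R_t$. Hence $P=R_t$ equals $R^a$ or $R^b$, and $Q=P\cap Q$.

In both cases $M_t$ accepts $(P,Q)$. Replace the contents of every $Y_t$ by such an accepting model, leaving $J$ unchanged elsewhere. Every vertex is again represented by an interval. Edges of $H$ inside $R_t$ survive, because they belong to $M_t$. The resulting graph is $H'$. ∎

### 5.2 Contracting an edge of a large branch

Put
$$\tau_0=2k(2k+1)^2+2\omega+(2\omega+1)(2k+2),$$
$$\tau=4\omega+2\omega^2+(2\omega+1)(\tau_0+4\omega)=O(k\omega^2).$$
Assume that Rule 3 does not apply and that $|W|>\tau$.

For $T\subseteq W$ with $|T|>4\omega$, let $A(T)$ be its $2k+1$ vertices with the smallest right endpoints. Let $B(T)$ be its $2k+1$ vertices with the largest left endpoints. The *core* of $T$ is the open segment
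$$\Big(\max_{a\in A(T)}r(a),\ \min_{b\in B(T)}\ell(b)\Big).$$
All but at most $2(2k+1+\omega)\le4\omega$ intervals of $T$ lie inside its core.

**Step 1: choose a cell.** At most $2\omega^2$ intervals contain a cut point of the core of $W$. So some cell of that core contains a set $T$ of more than $\tau_0+4\omega$ intervals; we take $T$ to be all intervals inside this cell. For all $a\in A(W)$ and $b\in B(W)$, we have $T\subseteq X(a,b)$, and
$$\text{a vertex outside }X(a,b)\text{ with a neighbour in }T\text{ is complete to }T.\tag{4}$$
Indeed, such a vertex is a boundary interval of the core and meets the cell.

**Step 2: mark minimum cuts.** For each $a'\in A(T)$ and $b'\in B(T)$, put
$$X'=X(a',b')\subseteq T,\qquad S_1=N(X')\setminus N(b'),\qquad S_2=N(X')\setminus N(a').$$
The sets $S_1$ and $S_2$ are disjoint. The *cut* of a partition $X'=X'_1\cup X'_2$, whose parts may be empty, consists of the edges between $S_1\cup X'_1$ and $S_2\cup X'_2$ that have an end in $X'$. Compute one partition with minimum cut weight. If this weight is at most $k$, mark the edges of its cut. In total, at most $k(2k+1)^2$ edges are marked.

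**Step 3: find an unmarked edge.** Let $T_0$ be the set of vertices inside the core of $T$, so $|T_0|>\tau_0$. We claim that $G[T_0]$ has an unmarked edge $uv$.

Suppose not, and discard from $T_0$ the ends of all marked edges. The remaining intervals are pairwise disjoint and meet only boundary intervals of the core of $T$. At most $2\omega$ of them contain a cut point. Among the others, $2k+3$ lie in one cell and therefore have the same neighbourhood. Then Rule 3 applies, a contradiction.

**Rule 4.** Contract $uv$. When two edges become parallel, merge them and add their weights, capping the sum at $k+1$.

**Lemma 12.** Rule 4 is safe.

*Proof.* Let $H$ be a solution for $G$. Choose clean vertices $a\in A(W)$, $b\in B(W)$, $a'\in A(T)$ and $b'\in B(T)$. Put $X=X(a,b)$, and take $X',S_1,S_2,X'_1,X'_2$ from Step 2 for $a',b'$. Let $D_1,\dots,D_s$ be the components of $H[X]$, with $a'\in D_p$ and $b'\in D_q$.

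Start with $X_t=D_t\setminus X'$ for every $t$. Add $X'_1$ to $X_p$ and $X'_2$ to $X_q$. A vertex outside $X$ that is complete to $D_p$ or $D_q$ is complete to $T$ by (4). So Lemma 11 applies with $X^\circ=X$ and gives an interval subgraph $H'$.

The graph $H'$ contains every edge of $H$ with no end in $X'$. It also contains every edge of $G$ from $X'$ to $V(G)\setminus X$. Indeed, by (4) the outer end of such an edge is adjacent to the clean vertices $a'$ and $b'$, so it lies in $R_p\cap R_q$.

Every vertex of $N(X')\cap X$ is adjacent to $a'$ or $b'$, and hence lies in $D_p\cup D_q$. If $p=q$, then $H'$ contains all edges of $G$ with an end in $X'$.

If $p\ne q$, no vertex of $X$ is adjacent to both $a'$ and $b'$. Thus $N(X')\cap X=S_1\cup S_2$, with $S_1\subseteq D_p$ and $S_2\subseteq D_q$. Among edges with an end in $X'$, the graph $H'$ omits only the minimum cut from Step 2. The graph $H$ omits the whole cut of the partition $(X'\cap D_p,\,X'\setminus D_p)$, which weighs at least as much. In particular, the minimum cut has weight at most $k$ and was marked.

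In both cases $H'$ is a solution. It contains $uv$, since $uv$ is unmarked and $u,v\in T_0\subseteq X'$. Replacing the intervals of $u$ and $v$ by their union gives a solution for $G/uv$ of no greater cost.

Conversely, let $H$ be a solution for $G/uv$. Choose clean $a\in A(W)$ and $b\in B(W)$. Let $X^\circ$ be the image of $X=X(a,b)$ under the contraction, and let $X_t$ be the preimage of the component $D_t$ of $H[X^\circ]$. By (4), $u$ and $v$ have the same neighbours outside $X$, so Lemma 11 applies.

The resulting graph $H'$ contains $uv$ and every edge whose image is in $H$. Edges deleted by $H$ have weight at most $k$, so capping did not change their weights. Hence $H'$ costs no more than $H$. ∎

### 5.3 The size bound

Apply Rules 3 and 4 exhaustively. Each application reduces the number of vertices, so this takes polynomial time. Afterwards every branch has at most $\tau$ vertices.

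**Lemma 13.** A yes-instance reduced in this way has $O(k^3\omega^3)$ vertices.

*Proof.* Fix a solution $H$ and a model of it; $\ell$ and $r$ now refer to this model. The at most $4k$ endpoints of dirty vertices divide the line into at most $4k+1$ open *zones*. At most $4k\omega$ intervals contain one of these endpoints. Every other interval is clean and lies inside a zone.

Fix a zone that contains an interval. Among the intervals inside it, let $x$ have the smallest right endpoint and $z$ the largest left endpoint. Let $X$ be the set of vertices inside $(r(x),\ell(z))$. Every other interval inside the zone contains $r(x)$ or $\ell(z)$, so there are at most $2\omega$ of them.

Let $W$ be a component of $G[X]$. Since $X\cup\{x,z\}$ is clean, $W$ is a component of $G-(N[x]\cup N[z])$. Dirty vertices of $N(W)$ cover the zone, so they are pairwise adjacent in $H$. As $H$ is a subgraph of $G$, it follows that $G[N[W]]=H[N[W]]$. Restricting the model to $[r(x),\ell(z)]$ now shows that $W$ is a branch. Hence $|W|\le\tau$.

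At most $2\omega$ components of $G[X]$ contain a cut point of $(r(x),\ell(z))$. The components inside any one cell are complete to the same set and have no other outside neighbours. By Rule 3, there are at most $2k+2$ per cell. So $G[X]$ has $O(k\omega)$ components.

Summing over the zones gives $O(k^2\omega\tau)=O(k^3\omega^3)$ vertices. ∎

If the reduced instance exceeds this bound, reject. Otherwise it has $O(k^{30})$ vertices, which proves the second assertion of Theorem 2.

We remove the weights by the standard argument of [6]. The weighted problem is in NP, and unweighted Interval Edge Deletion is NP-complete [14]. A polynomial-time many-one reduction therefore turns our weighted instance into an equivalent unweighted instance of size $k^{O(1)}$. Its budget can be capped at its number of edges. This is a polynomial kernel. ∎

## 6. What remains open

We have not optimized the exponents. Section 5 uses the fact that a solution is a subgraph of the input, so it does not give a polynomial kernel for Interval Editing. That question remains open.
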